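# A positive proportion of primes are ordinary for every newform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ordinary primes of every newform of weight $k\ge2$ and level $N$ have lower density at least $c_\varepsilon(kN)^{-1-\varepsilon}$. For Ramanujan's $\Delta$ we raise the known lower density from $1/500$ to $1/300$. We also prove the folklore conjecture that there are no nonzero holomorphic magnetic modular forms. The proof expands a difference of primitives of the form in quasi-meromorphic modular forms with poles of increasing order at an elliptic point.

## 1. Introduction

Write $q=e^{2\pi i\tau}$ and $\theta=q\,d/dq$. Let $f=\sum a_nq^n$ be a normalized newform of weight $k\ge2$, level $N$ and any character, with coefficient field $K_f$. Let $\omega_f(p)\in[0,1]$ be the proportion of embeddings $K_f\to\overline{\mathbb Q}_p$ under which $a_p$ is a unit. We call $p$ *ordinary* if $\omega_f(p)>0$. When $K_f=\mathbb Q$, this means $p\nmid a_p$.

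### Previous results

The ordinary primes of a non-CM newform are expected to have density one; see Gouvêa [Go]. This is known in weights 2 and 3 by Gee [Ge, Lemma 3.2]; for related low-weight results see [Su, WZ]. The CM case is classical.

In weight at least 4, even the infinitude of ordinary primes was recently open for every concrete non-CM newform [Zu]. The preprint [R] proves that the ordinary primes of $\Delta$ have lower density greater than $1/500$. To our knowledge, this is the best previous result, and the problem for general newforms has remained open.

### New results

**Theorem 1.** For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that every newform $f$ of weight $k\ge2$ and level $N$ satisfies
$$\liminf_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}\omega_f(p)\ \ge\ c_\varepsilon(kN)^{-1-\varepsilon}.$$
In particular, the ordinary primes of $f$ have positive lower natural density.

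**Theorem 2.** The primes $p$ with $p\nmid\tau(p)$ have lower natural density greater than $1/300$.

Both theorems follow from bounds on denominators. For a series $f$ with coefficients $a_n$ ($n\ge1$) in a number field $K$, put
$$\mathfrak d_f(X)=\{c\in\mathcal O_K: ca_n/n\in\mathcal O_K\text{ for all }n\le X\},$$
$$\ell_f(X)=\frac{\log \mathrm N\mathfrak d_f(X)}{[K:\mathbb Q]},\qquad \lambda(f)=\liminf_{X\to\infty}\frac{\ell_f(X)}X.$$
The number $\lambda(f)$ is unchanged by enlarging $K$ or multiplying $f$ by a nonzero algebraic number.

**Theorem 3.** Let $f=\sum_{n\ge1}a_nq^{n/N}$ be a nonzero holomorphic modular form of integer weight $k\ge2$ on a congruence subgroup, with algebraic coefficients. Then $\lambda(f)>0$.

A form is *magnetic* if the numbers $a_n/n$ have bounded denominators. Theorem 3 proves the folklore conjecture, recorded by Paşol–Zudilin [PZ] and Bönisch–Duhr–Maggio [BDM], that no nonzero holomorphic form is magnetic. (Weight 1 is trivial, since all conjugates of $a_n/n$ then tend to zero.)

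We do not prove density one, nor ordinarity at all places above $p$ simultaneously.

### Method and credit

Bringmann and Kane [BK] differentiate repeatedly with respect to a second point to produce forms with poles of every order at an elliptic point. They expand meromorphic forms in this family, extend the expansions to products with powers of $E_2$, and read off Fourier coefficients.

Our proof has an expansion of similar shape, built from the non-modular primitive $F=\sum a_nq^n/n$. Taylor expansion in a second point writes $F(\tau+\frac13)-F(\tau)$ as an infinite sum of quasi-meromorphic forms with poles of increasing order at points equivalent to $i$. Their degree in $E_2$ stays bounded, and the sum converges geometrically in the 3-adic norm. This forces a determinant of Fourier coefficients to be highly divisible by 3. The product formula then forces $F$ to have large denominators.

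The reduction to denominators, and their estimation by a determinant of Fourier coefficients, appear for $\Delta$ in [R]. We use no result of that paper. Our expansion is an explicit version of the overconvergence of primitives of $p$-depleted forms, due to Coleman [Co]. Playing $p$-adic convergence against denominators follows Calegari [Ca], and the determinant estimate is in the spirit of Calegari–Dimitrov–Tang [CDT].

### Standard facts

The space $M_k(\Gamma_1(N))$ has a basis with integer Fourier coefficients. Thus a form with algebraic coefficients has bounded denominators, its coefficients lie in a number field, and its conjugates are modular forms.

Quasimodular forms are polynomials in $E_2$ over modular forms, and they are stable under $\theta$ [Za, §5]. The function $E_2$ is transcendental over the field generated by modular forms. The *depth* is the degree in $E_2$.

## 2. Coordinates

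### Level 2

Put
$$u=\frac{\Delta(2\tau)}{\Delta(\tau)},\qquad s=\frac u{1+64u},\qquad h=s(1-64s),\qquad z=1-128s,$$
$$P=2E_2(2\tau)-E_2(\tau),\qquad G=zP^2,\qquad E=2E_2(2\tau)+E_2(\tau).$$
All these series have integer coefficients, with $s=q+\cdots$ and $P=1+\cdots$. The ring of modular forms on $\Gamma_0(2)$ is $\mathbb C[P,G]$, and the ring of quasimodular forms is $\mathbb C[P,G,E]$. The zeros of $P$ form the orbit of the elliptic point $(1+i)/2$.

Since $\theta u=Pu$, we have $\theta s=hP$. We also use the classical identities
$$\theta P=\frac{EP-3G}{12},\qquad \theta G=\frac{EG-3P^3}{6},\qquad \theta E=\frac{E^2-9P^2}{24},\tag{1}$$
$$\Delta(\tau)+64\Delta(2\tau)=hP^6,\qquad \Delta(\tau)-64\Delta(2\tau)=zhP^6.\tag{2}$$

### Level 18

Split $\sum_{n\ge0}q^{n(n+1)/2}=\psi_0+\psi_1$, where $\psi_1$ consists of the terms with $n\equiv1\pmod3$. Then $\psi_0\in1+q^3\mathbb Z[[q^3]]$ and $\psi_1\in q\mathbb Z[[q^3]]$. By Jacobi's triple product, $\psi_0$ has no zeros in $|q|<1$.

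The function $t=\psi_1/\psi_0=q-q^4+\cdots$ is Ramanujan's cubic continued fraction evaluated at $3\tau$. It is a modular function on $\Gamma_0(18)$. With $w=t(\tau/3)^3$, Ramanujan's identities [Be, Ch. 20, Entry 1; Ch] give
$$w=\frac{t(1-t+t^2)}{1+2t+4t^2},\qquad u=\frac{w(1+w)^3}{(1-8w)^3}.$$
Hence
$$u=\frac{t(1-t+t^2)(1+t)^9}{(1+2t+4t^2)(1-2t)^9}.\tag{3}$$
Define two more elements of $q+q^2\mathbb Z[[q]]$:
$$x=\frac t{1+t},\qquad \xi=\frac{x(1-x)}{1-3x}=\frac{\psi_0\psi_1}{\psi_0^2-\psi_0\psi_1-2\psi_1^2}.$$

Let $\zeta$ be a primitive cube root of unity, and let $\sigma_\zeta$ be the substitution $q\mapsto\zeta q$. Then $\sigma_\zeta t=\zeta t$. Set
$$y_\zeta=(\sigma_\zeta s-s)/h.$$

### A 3-adic ring

Let $K\ni\zeta$ be a number field. Fix a completion $K_v$ at a place above 3, with ring of integers $\mathcal O$, and normalize $v(3)=1$. For a $q$-series $g$, let $v(g)$ be the infimum of the valuations of its coefficients.

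Put $\varpi=\zeta-1$, so that $v(\varpi)=1/2$, and let
$$\mathcal R=\mathcal O[[\varpi x]]\subset\mathcal O[[q]].$$

**Lemma 4.** We have $\mathcal R=\mathcal O[[\varpi z]]$, the series in $z$ converging for $v$. Moreover:

1. $y_\zeta\in\varpi\mathcal R$, and $y_{\zeta^2}(z)=-y_\zeta(-z)$ as series in $z$.
2. $\xi\in3^{-1}\mathcal R$, and $\xi$ is an even series in $z$.

*Proof.* By (3),
$$u=\frac{xU}{1-x},\qquad U=\frac{1-3x+3x^2}{(1+3x^2)(1-3x)^9}\in1+3x\mathcal R.$$
The element $J=1+63x+64x(U-1)$ therefore lies in $1+\varpi x\mathcal R$. We have
$$s=xU/J,\qquad 1-64s=(1-x)/J.$$
Thus $\mathcal R=\mathcal O[[\varpi s]]$ and $h\in x(1-x)\mathcal R^\times$. Since $\varpi z=\varpi-128\varpi s$, also $\mathcal R=\mathcal O[[\varpi z]]$.

Next,
$$\sigma_\zeta x=\frac{\zeta x}{1+\varpi x},\qquad \sigma_\zeta x-x=\frac{\varpi x(1-x)}{1+\varpi x}\in\varpi h\mathcal R.$$
For every $g\in\mathcal R$, the difference $\sigma_\zeta g-g$ is divisible in $\mathcal R$ by $\varpi(\sigma_\zeta x-x)$. Taking $g=\varpi s$ gives $y_\zeta\in\varpi\mathcal R$. The formula for $\xi$ gives $3\xi\in\mathcal R$.

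Finally, consider the involution $\iota:t\mapsto-1/(2t)$. It sends $x$ to $(1-x)/(1-3x)$, so it induces a continuous automorphism of $\mathcal R$. It fixes $\xi=x\cdot\iota x$. By (3), $\iota u=1/(4096u)$. Hence
$$\iota s=\tfrac1{64}-s,\qquad \iota z=-z,\qquad \iota h=h.$$
Since $\iota\sigma_\zeta=\sigma_{\zeta^2}\iota$, we obtain $\iota y_\zeta=-y_{\zeta^2}$. ∎

## 3. Expansion in forms with poles at an elliptic point

Let $M$ be even. Take either $\Gamma=\Gamma_0(M)$ with a Dirichlet character $\chi$, or $\Gamma=\Gamma_1(M)$ with $\chi=1$. Let $\mu$ be the index of the image of $\Gamma$ in $\mathrm{PSL}_2(\mathbb Z)$.

Let $V_n(\kappa,e,\chi)$ be the $K_v$-span of the series $P^{-2n}g$, where $g$ is a quasimodular form on $\Gamma$ of weight $\kappa+4n$, depth at most $e$ and character $\chi$, with coefficients in $K$. These spaces increase with $n$ and consist of series with bounded coefficients. Under multiplication, the parameters $n,\kappa,e$ add and the characters multiply. We have $z\in V_1(0,0,1)$. The valence formula gives
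$$\dim V_n(\kappa,e,\chi)\le\frac{(e+1)\mu}{3}\,n+O(1).\tag{4}$$

Say that $g$ has a *good expansion* in a sequence of spaces $(W_n)$ if
$$g=\sum_{n\ge0}g_n,\qquad g_n\in W_n,$$
and for each $\rho<1/2$ there is a constant $C$ with $v(g_n)\ge\rho n-C$ for all $n$. Multiplying good expansions in the spaces $V_n$ gives a good expansion of the product.

**Proposition 5.** Let $f=\sum_{n\ge1}a_nq^n\in M_k(\Gamma,\chi)$, with $k\ge2$ and $a_n\in\mathcal O_K$. Put $F=\sum a_nq^n/n$. Then $F(\zeta q)-F(q)$ has a good expansion in $V_n(k-2,k-2,\chi)$.

*Proof.* Regard $F$ as a power series in $s$, and put
$$B_n=\frac{h^n}{n!}\frac{d^nF}{ds^n}.$$
Since $\sigma_\zeta s=s+hy_\zeta$, Taylor's formula gives the formal identity
$$F(\zeta q)-F(q)=\sum_{n\ge1}y_\zeta^{\,n}B_n.\tag{5}$$
From $\theta s=hP$ and $dh/ds=z$, we get
$$B_1=\frac fP,\qquad (n+1)B_{n+1}=\frac{\theta B_n}{P}-nzB_n.\tag{6}$$

We claim that $B_n\in V_n(k-2,k-2,\chi)$. The weight and pole order follow by induction from (6) and
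$$P^{-1}\theta(P^{-2n}g)=P^{-2n-2}(P\,\theta g-2ng\,\theta P).$$
For the depth, let $g$ be a meromorphic modular form of weight $k-2-2j$. Then
$$\theta(gE_2^j)=\frac{k-2-j}{12}\,gE_2^{j+1}+(\text{terms of depth at most }j).$$
The leading term vanishes when $j=k-2$. So the depth never exceeds $k-2$, proving the claim.

The series $dF/ds=f/(hP)$ lies in $\mathcal O[[s]]$. The operator $\frac1{(n-1)!}(d/ds)^{n-1}$ preserves this ring, so $v(nB_n)\ge0$.

By Lemma 4, $y_\zeta^{\,n}=\sum_{i\ge0}c_{n,i}z^i$ with $v(c_{n,i})\ge(n+i)/2$. Thus (5) also converges for $v$, and it can be rearranged as $\sum_{m\ge1}g_m$, where
$$g_m=\sum_{n+i=m}c_{n,i}z^iB_n\in V_m,\qquad v(g_m)\ge m/2-\log_3m.\qquad∎$$

## 4. Independence and orders of vanishing

**Lemma 6.** Let $H_1,\dots,H_m$ be holomorphic on the upper half-plane. Suppose that $\theta H_1,\dots,\theta H_m$ are linearly independent elements of $M_k(\Gamma')$, where $k\ge2$ and $\Gamma'$ is a congruence subgroup. Then the $H_i$ are algebraically independent over the field $\mathcal F$ generated by the quasimodular forms on $\Gamma'$.

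*Proof.* We use the Kolchin–Ostrowski theorem [Ko]. It says that if primitives of elements of a differential field of characteristic zero, lying in an extension with the same constants, are algebraically dependent over that field, then a nontrivial constant linear combination of them lies in the field. So it suffices to rule out $H\in\mathcal F$ with $0\ne\theta H\in M_k(\Gamma')$.

Let $\mathsf W$ be the derivation that multiplies a form by its weight, and let $\mathsf L=12\,\partial/\partial E_2$. These derivations extend to $\mathcal F$ and satisfy
$$[\mathsf W,\theta]=2\theta,\qquad[\mathsf W,\mathsf L]=-2\mathsf L,\qquad[\mathsf L,\theta]=\mathsf W.$$
The first relation shows that $\mathsf WH-(k-2)H$ is constant.

If $k>2$, add a constant to $H$ to make this difference zero. If $k=2$, it is already zero. Indeed, $\mathcal F=\mathcal F_0(g)$, where $\mathcal F_0$ is the weight-zero subfield and $g$ has minimal positive weight. The derivation $\mathsf W$ is a multiple of $g\,\partial/\partial g$, and $1/g$ has no rational primitive.

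Thus $H$ has weight $k-2$. Starting from $\mathsf L\theta H=0$, induction gives
$$\theta\mathsf L^jH=-j(k-1-j)\,\mathsf L^{j-1}H\qquad(j\ge1).$$
Hence $\mathsf L^{k-1}H$ is a constant of weight $-k$, and so is zero. It follows that $Y=\mathsf L^{k-2}H$ is a meromorphic modular form of weight $2-k$, and that $\theta^{k-1}Y=c\,\theta H$ with $c\ne0$.

This equation shows that $Y$ has no pole in the upper half-plane. Bol's identity $\theta^{k-1}(Y|_{2-k}\gamma)=(\theta^{k-1}Y)|_k\gamma$ shows that it has none at the cusps. A holomorphic form of weight at most zero is constant. So $\theta H=0$, a contradiction. ∎

Call a $q$-series *holonomic* if, as a series in $\xi$, it satisfies a nonzero linear differential equation over $\mathbb C(\xi)$. Holonomic series are closed under sums, products, and differentiation and integration in $\xi$.

Meromorphic modular forms of nonnegative integer weight on congruence subgroups are holonomic [Za, Prop. 21]. So is a series $H$ with $\theta H$ modular of weight $k\ge2$, because $dH/d\xi=\theta H/\theta\xi$ has weight $k-2$. So is $E$, because (1) gives $E=12h\,dP/ds+3zP$.

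We use the following published result [CC, Os]; see also [CDT, §3.2].

**Theorem (Chudnovsky–Chudnovsky, Osgood).** Let $\Phi_1,\dots,\Phi_r\in\mathbb C[[\xi]]$ be holonomic and linearly independent over $\mathbb C(\xi)$, and let $\varepsilon>0$. There is a constant $C$ such that, for every $L$, each nonzero sum $\sum Q_\beta\Phi_\beta$ with $Q_\beta\in\mathbb C[\xi]$ of degree less than $L$ vanishes at $0$ to order at most $(r+\varepsilon)L+C$.

## 5. The determinant

**Proposition 7.** Let $f\in qK[[q]]$ and $\Phi_1,\dots,\Phi_r\in K[[q]]$, with $r\ge5$. Let $D_1,\dots,D_r$ be nonnegative integers with mean $D>0$, and let $S>0$. Assume:

- **(a)** The $\Phi_\beta$ are holonomic and linearly independent over $\mathbb C(\xi)$. All their conjugates converge for $|q|<1$.
- **(b)** For every $X$, the coefficients of $\Phi_\beta$ of index at most $X$ lie in $\mathfrak d_f(X)^{-D_\beta}$.
- **(c)** For each $v\mid3$, all the $\Phi_\beta$ have good expansions in one increasing sequence of $K_v$-spaces $W_n$ of series with bounded coefficients, where $z^2W_n\subset W_{n+2}$ and $\dim W_n\le Sn+O(1)$.

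Then
$$2D\,\lambda(f)\ \ge\ \frac{\log3}{2S}-\frac{\log r+3/2}{r}.\tag{7}$$

*Proof.* All the data are fixed. Let $L\to\infty$ and put $n=rL$.

The $n$ series $\xi^l\Phi_\beta$, with $0\le l<L$, are linearly independent. Let $T_1<\dots<T_n$ be the orders of vanishing that occur in their span. Define
$$\mathcal D=\det\big([q^{T_i}]\,\xi^l\Phi_\beta\big)_{i,(l,\beta)}\in K.$$
Passing to a basis with orders $T_1,\dots,T_n$ shows that $\mathcal D\ne0$. It also shows that $\mathcal D$ is unchanged if all $n$ series are multiplied by one power series with constant term 1.

By the Chudnovsky–Osgood theorem, and since the $T_i$ are distinct,
$$T_n=(1+o(1))n,\qquad \sum_iT_i=\tfrac12n^2+o(n^2).\tag{8}$$

**Places above 3.** Choose $e_1,e_2,\ldots\in\mathcal O[[q]]$ so that, for every $m$, the first $\dim W_m$ of them form an $\mathcal O$-basis of $W_m\cap\mathcal O[[q]]$. This is possible because these modules are free of finite rank and each is saturated in the next.

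Fix $0<\rho<1/2$. By Lemma 4, $\xi^l$ is an even series in $z$ lying in $3^{-l}\mathcal O[[\varpi z]]$. By (c), we can therefore write
$$\xi^l\Phi_\beta=\sum_mg_m,\qquad g_m\in W_m,\qquad v(g_m)\ge\rho m-l-C,$$
with $C$ independent of $l$ and $L$.

The vector $e_i$ occurs in $g_m$ only if $i\le Sm+O(1)$. So its total coefficient in $\xi^l\Phi_\beta$ has valuation at least $\rho i/S-l-O(1)$.

Expand $\mathcal D$ multilinearly in its columns. A nonzero term involves $n$ distinct vectors $e_i$, whose indices sum to at least $n^2/2$. The sum of $l$ over all columns is $n(L-1)/2$. Since $\rho$ can be taken arbitrarily close to $1/2$,
$$v(\mathcal D)\ge\frac{n^2}2\left(\frac1{2S}-\frac1r\right)-o(n^2).\tag{9}$$

**Archimedean places.** Fix any embedding $K\to\mathbb C$. Replace $\xi^l$ by $\xi^l(1+\xi)^{L-1-l}$, a unitriangular change of basis. Then multiply all the series by $(\psi_0^2-\psi_0\psi_1-2\psi_1^2)^{L-1}$. Neither operation changes $\mathcal D$, and the series become
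$$(\psi_0\psi_1)^l(\psi_0^2-2\psi_1^2)^{L-1-l}\,\Phi_\beta.\tag{10}$$

On the circle $|q|=e^{-1/r}$, put $Q=|\psi_0|^2+2|\psi_1|^2>0$. Then
$$|\psi_0^2-2\psi_1^2|\le Q,\qquad|\psi_0\psi_1|\le Q/\sqrt8.$$
By Parseval's identity, the mean of $Q$ on this circle is
$$e^{1/(4r)}\sum_{j\ge0}\left(e^{-(j+1/2)^2/r}+e^{-9(j+1/2)^2/r}\right)\ \le\ A:=\tfrac23e^{1/(4r)}\sqrt{\pi r}.$$
The inequality follows from Poisson summation:
$$\sum_{j\in\mathbb Z}e^{-c(j+1/2)^2}=\sqrt{\pi/c}\,\sum_{j\in\mathbb Z}(-1)^je^{-\pi^2j^2/c}\le\sqrt{\pi/c}.$$

Let $\Omega$ be holomorphic and zero-free in the disc $|q|<e^{-1/r}$, with $|\Omega|=Q$ on the boundary. By concavity of the logarithm, $|\Omega(0)|\le A$.

Multiply the series (10) by $(\Omega(0)/\Omega)^{L-1}$, which again leaves $\mathcal D$ unchanged. The resulting functions are bounded on the disc by $C'A^{L-1}8^{-l/2}$, with $C'$ independent of $L$. Cauchy's estimate gives
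$$|\mathcal D|\le n!\,(C')^n\,e^{\sum T_i/r}\,\big(8^{-1/4}A\big)^{n(L-1)}.$$
For $r\ge5$ we have
$$1+\frac1{2r}+\log\frac{4\pi}9-\frac12\log8<0.4.$$
Together with (8), this yields
$$\log|\mathcal D|\le\frac{n^2}{2}\cdot\frac{\log r+0.4}{r}+o(n^2).\tag{11}$$

**The product formula.** By (b), $\mathcal D\in\mathfrak d_f(T_n)^{-nD}$. Use this at the finite places not above 3, use (9) above 3, and use (11) at infinity. The product formula gives
$$nD\,\ell_f(T_n)\ge\frac{n^2}2\left(\frac{\log3}{2S}-\frac{\log r+0.4+\log3}{r}\right)-o(n^2).$$
Now $0.4+\log3<3/2$. The function $\ell_f$ is nondecreasing, and $T_n=(1+o(1))rL$ as $L$ runs through all large integers. This proves (7). ∎

## 6. Proofs of the theorems

### Proof of Theorem 3

After rescaling $\tau$ and $f$, we may assume that $f=\sum a_nq^n$ has algebraic integer coefficients and is modular on some $\Gamma_1(N)$.

If $f(\tau)=g(3\tau)$ for a $q$-series $g$, then $g$ is a form of the same kind, and $\ell_g(X)\le\ell_f(3X)$. So we may assume that $a_n\ne0$ for some $n$ prime to 3. Let $n_0$ be the least such index.

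Fix $m\ge3$. Take $\Gamma=\Gamma_0(2^mN)$ if $f$ has a character $\chi$, and otherwise take $\Gamma=\Gamma_1(2^mN)$. Let $K$ contain $\zeta$ and the $a_n$. For $0\le i\le m$, put
$$F_i(q)=\sum_{n\ge1}\frac{a_n}nq^{2^in},\qquad H_i(q)=F_i(\zeta q)-F_i(q).$$
Then $\theta F_i=2^if(2^i\tau)\in M_k(\Gamma,\chi)$. The $\theta H_i$ are modular forms of weight $k$ on a common congruence subgroup $\Gamma'\subset\Gamma_0(18)$. They have distinct orders $2^in_0$, so they are linearly independent. By Lemma 6, the $H_i$ are algebraically independent over $\mathbb C(\xi)$.

Let the $\Phi_\beta$ be the $r=\binom{D+m}{m}$ monomials of degree exactly $D$ in $H_0,\dots,H_m$, and put $D_\beta=D$. Conditions (a) and (b) of Proposition 7 hold. By Proposition 5 and (4), condition (c) holds with
$$W_n=V_n\big((k-2)D,(k-2)D,\chi^D\big),\qquad S=kD\mu/3.$$
Thus
$$\frac{\log3}{2S}\ge\frac{1.6}{kD\mu},\qquad \frac{\log r+3/2}{r}\ll_mD^{1-m}.$$

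Choose $D=\lceil C_m(k\mu)^{1/(m-2)}\rceil$, with $C_m$ sufficiently large in terms of $m$. Then $r\ge5$, and the second quantity is at most $0.6/(kD\mu)$. Proposition 7 gives
$$\lambda(f)\ge\frac1{2k\mu D^2}\gg_m(k\mu)^{-1-2/(m-2)}.\tag{12}$$
In particular, $\lambda(f)>0$. ∎

### Proof of Theorem 1

Let $f$ be a normalized newform. Its coefficients are algebraic integers, so $\mathfrak d_f(X)$ divides $\operatorname{lcm}(1,\dots,\lfloor X\rfloor)$. Hence the places above any one prime contribute at most $\log X$ to $\ell_f(X)$. The primes $p\le\sqrt X$ and the primes ramified in $K_f$ together contribute $O_f(\sqrt X)$.

Let $\sqrt X<p\le X$ be unramified in $K_f$. If $pj\le X$, then $p\nmid j$ and $a_{pj}=a_pa_j$. Therefore a prime $\mathfrak p\mid p$ divides $\mathfrak d_f(X)$ at most once, and only if $a_p\notin\mathfrak p$. It follows that
$$\ell_f(X)\le\log X\sum_{p\le X}\omega_f(p)+O_f(\sqrt X).$$
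By the prime number theorem,
$$\liminf_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}\omega_f(p)\ge\lambda(f).\tag{13}$$

Since $a_1=1$, estimate (12) applies to $f$ itself, with $\Gamma=\Gamma_0(2^mN)$. Its index satisfies $\mu\ll_mN^{1+1/m}$. Taking $m$ large in terms of $\varepsilon$ proves the theorem. ∎

### Proof of Theorem 2

We use the Fricke involution to halve the spaces $W_n$. Take $f=\Delta$, $\Gamma=\Gamma_0(2)$ and $K=\mathbb Q(\zeta)$.

Define an involution of $K_v[P^{\pm1},G,E]$ by
$$P\mapsto-P,\qquad G\mapsto-G,\qquad E\mapsto E.$$
By (1), it commutes with $\theta$. It sends $z$ to $-z$, fixes $h$, and preserves the spaces $V_n$. Write $V_n^\pm$ for its eigenspaces.

For $\epsilon=\pm1$, let
$$f_\epsilon=\Delta(\tau)+64\epsilon\,\Delta(2\tau).$$
By (2), this form has sign $\epsilon$. Its primitive is $F_\epsilon=F(q)+32\epsilon F(q^2)$, where $F=\sum\tau(n)q^n/n$. For $\delta=\pm1$, define
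$$H_{\epsilon,\delta}=\big(F_\epsilon(\zeta q)-F_\epsilon(q)\big)+\delta\big(F_\epsilon(\zeta^2q)-F_\epsilon(q)\big).$$

By (6), the form $B_n$ attached to $f_\epsilon$ has sign $(-1)^n\epsilon$. By Lemma 4, the series $y_\zeta^{\,n}+\delta y_{\zeta^2}^{\,n}$ has parity $(-1)^n\delta$ in $z$. The proof of Proposition 5 therefore gives a good expansion of $H_{\epsilon,\delta}$ in the spaces $V_n^{\epsilon\delta}(10,10,1)$.

The four forms $\theta H_{\epsilon,\delta}$ span the same space as the parts of $\Delta(\tau)$ and $\Delta(2\tau)$ supported on exponents $1$ and $2$ modulo 3. These parts begin
$$q+\cdots,\qquad -24q^4+\cdots,\qquad -24q^2+4830q^5+\cdots,\qquad q^2+O(q^8).$$
They are linearly independent, so Lemma 6 applies to the four series $H_{\epsilon,\delta}$.

Let the $\Phi_\beta$ be the series
$$z^\nu H^\alpha E^jP^{39-5|\alpha|-j},\qquad \alpha\in\mathbb Z_{\ge0}^4,\quad j\ge0,\quad 10|\alpha|+j\le39.$$
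Here $H^\alpha$ is a monomial in the four $H_{\epsilon,\delta}$, and $\nu\in\{0,1\}$ is chosen for each $(\alpha,j)$ to make the total sign positive. Put $D_\beta=|\alpha|$.

These series are linearly independent over $\mathbb C(\xi)$, by Lemma 6 and the transcendence of $E_2$ over modular forms. They are holonomic, and their conjugates converge in the unit disc. So (a) holds. Condition (b) holds because $z,E,P\in\mathbb Z[[q]]$.

Each $\Phi_\beta$ has a good expansion in $W_n=V_n^+(78,39,1)$. The space $V_n(78,39,1)$ has the basis
$$E^jP^{39-j}z^i,\qquad 0\le j\le39,\quad 0\le2i\le2n+39-j,$$
whose elements have signs $(-1)^{39-j+i}$. Thus $\dim W_n=20n+O(1)$, and (c) holds with $S=20$.

Counting the series with $|\alpha|=0,1,2,3$ gives
$$r=40+4\cdot30+10\cdot20+20\cdot10=560,\qquad D=\frac{120+2\cdot200+3\cdot200}{560}=2.$$
Proposition 7 now yields
$$\lambda(\Delta)\ge\frac14\left(\frac{\log3}{40}-\frac{\log560+3/2}{560}\right)>\frac{0.02746-0.01398}{4}=0.00337>\frac1{300}.$$
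The theorem follows from (13). ∎
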